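\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm, vmargin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{prop}{Proposition}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\renewcommand\P{\mathbb{P}}
\newcommand\Griff{\operatorname{Griff}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sym{\operatorname{Sym}}

\begin{document}
\title{Abelian threefolds with torsion in the Griffiths group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an elliptic curve $E$, defined over $\Q$, for which the Griffiths group of the complex threefold $E^3$ contains an element of order 5. Elements of order 2 and 3 are obtained on two-parameter families of abelian threefolds.
\end{abstract}
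\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective threefold. Its \emph{Griffiths group} $\Griff(X)$ is the group of homologically trivial 1-cycles on $X$ modulo algebraic equivalence. Griffiths showed that it can have elements of infinite order \cite{G}. Elements of finite order are harder to produce, since one must show both that a cycle is not algebraically trivial and that a multiple of it is.

The first ones were found by Schoen on hypersurfaces in $\P^4$ \cite{S}. Other examples, in higher dimension, are due to Totaro \cite{T1}, Soul\'e and Voisin \cite{SV}, and Schreieder \cite{Sc}. These later constructions rest on torsion in the integral cohomology, so they say nothing about abelian varieties. The Griffiths group of a very general abelian threefold has infinite rank \cite{N} and is infinite modulo every prime \cite{T2}, but the method of Bloch and Esnault \cite{BE}, which gives the latter result, serves to restrict torsion cycles rather than to construct them.

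Can the Griffiths group of a complex abelian threefold have torsion? I know of no example in the literature. We show here that it can, already for the cube of an elliptic curve. Our main example is built from the space of equilateral plane pentagons, a surface of genus 4 on which $\mathfrak{S}_5$ acts. The symmetry forces the cycle to have finite order. It also allows us to compute one of its periods, which turns out to be the probability that four random unit steps in the plane end within distance 1 of the origin. That probability is $\frac15$. We also obtain the orders 2 and 3; I do not know whether any prime $\geq 7$ occurs.

Automorphisms have been used to prove that the Ceresa cycle or the modified diagonal of a curve is torsion, in various senses, in \cite{B}, \cite{BS}, \cite{QZ} and \cite{LS}. Step 1 below is a form of that argument, and Bring's curve is among the examples of \cite{QZ}. What we need in addition is that the torsion cycle survives modulo algebraic equivalence. For this we use the harmonic volume of Harris \cite{H}, who already met the value $\frac12$ on hyperelliptic curves. A different approach to the non-vanishing of modified diagonals, by semistable reduction, is developed in \cite{SS}. For the relation between pentagons and Bring's curve, see also \cite{R}.

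\section{The result}
\begin{prop}
$a)$ Let $E$ be the elliptic curve $y^2=4t^3-83t^2+72t-16$. The group $\Griff(E^3)$ contains an element of order $5$.

$b)$ Let $p_1,p_2,p_3$ be very general complex numbers. There are elliptic curves $E_i$, isogenous to $y^2=x(x-p_j)(x-p_k)$ for $\{i,j,k\}=\{1,2,3\}$, such that $\Griff(E_1\times E_2\times E_3)$ contains an element of order $2$.

$c)$ Let $J$ be the Jacobian of the curve $y^3=P(x)$, with $P$ a very general polynomial of degree $4$. The group $\Griff(J)$ contains an element of order $3$.
\end{prop}

\noindent\textit{Proof} : We will use the Abel--Jacobi map in the following form. Let $A$ be an abelian threefold, and let $N\subset H_3(A,\Z)$ be the largest Hodge substructure of type $\{(-2,-1),(-1,-2)\}$. A 3-chain $\Gamma$ on $A$ has a class $[\Gamma]\in H_3(A,\R)$, defined by integrating translation invariant forms. If a 1-cycle $z$ is algebraically trivial, then $z=\partial\Gamma$ for some integral chain $\Gamma$ with $[\Gamma]\in N_\R$ \cite{G}.

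For $\Omega\in H^3(A,\Z)$, viewed as an invariant form, and a homologically trivial cycle $z=\partial \Gamma$, put
\[\langle z,\Omega\rangle=\int_\Gamma\Omega\ \in\R/\Z .\]
Suppose that $\Omega$ belongs to an irreducible Hodge substructure $H\subset H^3(A,\Q)$ with $H^{3,0}\neq0$. The restriction $H\to N_\Q^*$ is a morphism of Hodge structures which is not injective, so it is zero. \emph{In that case $\langle\,\cdot\,,\Omega\rangle$ is a homomorphism $\Griff(A)\to\R/\Z$.}

\medskip
\noindent\textbf{1. The cycles.} Let $C$ be a smooth projective curve, and $A=E_1\times E_2\times E_3$ a product of elliptic curves. We view $M_i=\Hom(JC,E_i)$ as the group of morphisms $u_i:C\to E_i$ modulo translations. For $I\subset\{1,2,3\}$, let $u_I:C\to A$ have components $u_i$ for $i\in I$ and $0$ for $i\notin I$. Following \cite{GS}, we put
\[z(u_1,u_2,u_3)=\sum_I(-1)^{3-|I|}\,(u_I)_*[C].\]
This cycle is homologically trivial. Indeed $H^2(A)$ is spanned by classes which do not involve one of the factors $E_i$, and on such a class the terms $I$ and $I\cup\{i\}$ cancel. Translating the $u_i$ translates each term, so we get a map $z:M_1\times M_2\times M_3\to\Griff(A)$.

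This map is trilinear. Let us check additivity in the first variable. Denote by $\Delta_u\subset C\times E_1$ the graph of $u:C\to E_1$. For $I\subset\{2,3\}$, define $\varphi_I:C\times E_1\to A$ by $\varphi_I(x,e)=(e,0,0)+u_I(x)$. Then
\[z(u,u_2,u_3)=\sum_{I\subset\{2,3\}}(-1)^{|I|}(\varphi_I)_*(\Delta_u-\Delta_0).\]
The divisor $\Delta_{u+u'}-\Delta_u-\Delta_{u'}+\Delta_0$ is principal on each fiber $\{x\}\times E_1$, hence linearly equivalent to $D\times E_1$ for some divisor $D$ on $C$. The image of $D\times E_1$ under $\sum(-1)^{|I|}(\varphi_I)_*$ is $E_1\times\delta$, with $\delta$ a 0-cycle of degree 0 on $E_2\times E_3$. This is algebraically trivial, as required.

Composing the three maps $u_i$ with the same automorphism of $C$ does not change the cycle. Thus, if a finite group $G$ acts on $C$, we obtain a homomorphism from the group of coinvariants:
\begin{equation}\label{coinv}
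z:(M_1\otimes M_2\otimes M_3)_G\longrightarrow\Griff(A).
\end{equation}

\medskip
\noindent\textbf{2. Their periods.} Put $\T=\R/\Z$; we identify it with the unit circle when convenient. If $f:C\to\T^3$ is a smooth map with $f_*[C]=0$ in homology, let $\vol(f)\in\R/\Z$ be the volume of a 3-chain with boundary $f_*C$. It does not change when $f$ is translated.

Choose classes $a_i\in H^1(E_i,\Z)$, that is, continuous homomorphisms $a_i:E_i\to\T$. Let $\Omega=a_1\otimes a_2\otimes a_3\in H^3(A,\Z)$ be the pull back of the volume form of $\T^3$. The map $f=(a_1u_1,a_2u_2,a_3u_3):C\to\T^3$ is harmonic. If $f_*[C]=0$, we have
\[\langle z(u_1,u_2,u_3),\Omega\rangle=\vol(f).\]
Indeed, for $|I|\leq2$ the image of $(u_I)_*C$ in $\T^3$ bounds a chain in a subtorus of dimension $\leq2$, so it contributes nothing.

In the presence of enough symmetry, $f$ can be replaced by a map which is not harmonic. Suppose that we are given a real torus $T$ on which $G$ acts by affine transformations, a smooth $G$-equivariant map $\iota:C\to T$, and a homomorphism $\pi:T\to\T^3$, such that:

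\smallskip
(i) no nonzero translation invariant 3-form on $T$ is fixed by $G$;

(ii) $\pi\iota$ is homotopic to $f$, and $(\pi\iota)_*[C]=0$.

\smallskip
\noindent Then
\begin{equation}\label{period}
\langle z(u_1,u_2,u_3),\Omega\rangle=\vol(\pi\iota).
\end{equation}
To see this, fix a $G$-invariant area form on $C$. There is a unique function $\psi:C\to\operatorname{Lie}T$ with mean zero such that the 1-form $d\iota+d\psi$ is harmonic. By uniqueness $\psi$ is equivariant, and so is the homotopy $h(x,s)=\iota(x)+s\psi(x)$, $0\leq s\leq1$. Hence the linear form $\alpha\mapsto\int_{C\times[0,1]}h^*\alpha$ on translation invariant 3-forms is $G$-invariant, and vanishes by (i). Therefore $\vol(\pi\iota)=\vol(\pi(\iota+\psi))$. The harmonic maps $\pi(\iota+\psi)$ and $f$ are homotopic, so they differ by a translation. This gives \eqref{period}.

\medskip
\noindent\textbf{3. Pentagons.} Let $T$ be the quotient of $\T^5$ by the diagonal circle, and let
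\[\iota:\ C=\{(w_1,\ldots,w_5)\in T\mid w_1+\cdots+w_5=0\}\hookrightarrow T,\]
where the $w_j$ are complex numbers of modulus 1. Five such numbers with sum zero cannot lie on a real line through $0$, so $C$ is a smooth surface. The map $\pi:T\to\T^3$ given by $\pi(w)=(w_1/w_4,w_2/w_4,w_3/w_4)$ identifies $C$ with the level set $r=1$ of the function $r=|w_1+\cdots+w_4|$.

On the region $r\geq1$, the function $-r$ has five critical points, all nondegenerate: the minimum $(1,1,1,1)$, and the four permutations of $(1,1,1,-1)$, which have index 1. Hence $C$ is connected, orientable, of genus 4. The volume of the region $r<1$ is given by a classical theorem of Kluyver \cite{K} (see \cite{Be} for a short proof): for $n\geq2$, a sum of $n$ independent unit vectors in the plane, with uniformly distributed directions, has length $<1$ with probability $\frac1{n+1}$. Orienting $C$ as the boundary of this region, we get
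\begin{equation}\label{fifth}
(\pi\iota)_*[C]=0\qquad\text{and}\qquad\vol(\pi\iota)=\tfrac15 .
\end{equation}

An odd permutation of the $w_j$ reverses the orientation of $T$ and preserves the normal orientation of $C$. Complex conjugation does the opposite. Thus both reverse the orientation of $C$. We let $G=\mathfrak{S}_5$ act on $T$ by permuting the coordinates, \emph{the odd permutations being composed with complex conjugation}. This action preserves the orientation of $C$. We give $C$ the complex structure defined by a $G$-invariant metric.

The representation of $G$ on $H^1(T,\Q)$ is $V'=V\otimes\operatorname{sgn}$, where $V\subset\Q^5$ is the standard representation of dimension 4. Each vector of the natural basis of $(\Q^5)^{\otimes3}$ is fixed by a transposition, so the sign representation does not occur in $V^{\otimes3}$. In other words,
\begin{equation}\label{noinv}
(V'^{\otimes3})^G=0 .
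\end{equation}
In particular (i) holds. The function $w_1/w_2$ has degree 1 on the loop $w\mapsto(w,1,\omega,\omega^2,-w)$ in $C$, where $\omega=e^{2\pi i/3}$. So $\iota^*:V'\to H^1(C,\Q)$ is nonzero. Since $V'$ is rational and absolutely irreducible, it occurs in both $H^{1,0}(C)$ and $H^{0,1}(C)$. These spaces have dimension 4, hence $H^0(C,K_C)\cong V'_\CC$ and $H^1(C,\Q)\cong V'\oplus V'$.

\medskip
\noindent\textbf{4. The order 5.} The group $\mathfrak{S}_5$ acts faithfully on $C$, has trivial center, and does not embed in $\mathrm{PGL}_2(\CC)$. So $C$ is not hyperelliptic. Its canonical model lies in the hyperplane $\sum x_i=0$ of $\P^4$, with $G$ permuting the coordinates. It is cut out by a quadric and a cubic, which we can choose semi-invariant. They are then symmetric, because an alternating polynomial has degree $\geq10$. Thus $C$ is Bring's curve $\sum x_i=\sum x_i^2=\sum x_i^3=0$. Equivalently, $\prod(X-x_i)$ has no term in $X^4$, $X^3$ or $X^2$.

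Let $K\subset G$ be generated by $(12)$ and $(345)$. Normalize the coordinates by $x_1+x_2=1$, and put $t=x_1x_2$. The equations of $C$ say that $x_3,x_4,x_5$ are the roots of
\[X^3+X^2+(1-t)X+(1-2t).\]
The discriminant of this polynomial is $4t^3-83t^2+72t-16$. The function field of $C/K$ is generated by $t$ and the square root of the discriminant, so $C/K=E$. One finds $j(E)=-5^2\cdot241^3/2^3$. This is not an integer, so $E$ has no complex multiplication, and the Hodge structure $\Sym^3H^1(E,\Q)\subset H^3(E^3,\Q)$ is irreducible. It contains $H^{3,0}(E^3)$ after complexification.

Let $q:C\to E$ be the quotient map. The function $w_1/w_2:C\to\T$ is invariant under $K$, so its homotopy class is $q^*a$ for some $a\in H^1(E,\Z)$. For $i=1,2,3$, choose an even permutation $g_i$ such that $(w_1/w_2)\circ g_i=w_i/w_4$, and put $u_i=q\circ g_i$. Then (ii) holds with $a_1=a_2=a_3=a$. By \eqref{period} and \eqref{fifth}, the cycle $z=z(u_1,u_2,u_3)$ satisfies
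\[\langle z,a\otimes a\otimes a\rangle=\tfrac15 .\]
Since $a\otimes a\otimes a$ lies in $\Sym^3H^1(E,\Q)$, this is the value at $z$ of a homomorphism $\Griff(E^3)\to\R/\Z$.

On the other hand $M=\Hom(JC,E)$ embeds equivariantly in $\Hom(H^1(E,\Q),H^1(C,\Q))$, so $M_\Q$ is a sum of copies of $V'$. By \eqref{noinv} the group $(M^{\otimes3})_G$ is finite, and by \eqref{coinv} $z$ has finite order in $\Griff(E^3)$. That order is divisible by 5, which proves $a)$.

\medskip
\noindent\textbf{5. The order 2.} We now take $T=\T^3$, $\pi=\mathrm{Id}$, and for $C$ the surface $\sum_i\cos2\pi\theta_i=0$, which has genus 3. The translation $\tau$ by $(\frac12,\frac12,\frac12)$ exchanges the two sides of $C$, so $\vol(\iota)=\frac12$. Let $s_i$ be the composition of $\tau$ with the reflection $\theta_i\mapsto-\theta_i$. The $s_i$ preserve the orientation of $C$ and generate a group $G\cong(\Z/2)^3$. They reverse the orientation of $T$, so (i) holds.

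On $C$ the involutions $s_i$ have no fixed point, each $s_js_k$ has 4, and $s_1s_2s_3$ has 8. By the Hurwitz formula, $C/G$ is a sphere with five branch points: one for each $s_js_k$, and two for $s_1s_2s_3$. We choose the $G$-invariant complex structure on $C$ so that these points are respectively $p_i$, $0$ and $\infty$ in $\P^1$.

Let $\chi_i$ be the character of $G$ with $\chi_i(s_i)=-1$ and $\chi_i(s_j)=1$ for $j\neq i$. The quotient $C/\ker\chi_i$ is the curve $y^2=x(x-p_j)(x-p_k)$. Therefore the $\chi_i$-eigenlattice of $H^1(C,\Z)$ has rank 2, and is equal to $u_i^*H^1(E_i,\Z)$ for a morphism $u_i$ from $C$ to an isogenous elliptic curve $E_i$. It contains the class of $d\theta_i$, which we write $u_i^*a_i$. Then (ii) holds, and \eqref{period} gives
\[\langle z(u_1,u_2,u_3),a_1\otimes a_2\otimes a_3\rangle=\tfrac12 .\]

Any two of the ratios $p_2/p_3$, $p_3/p_1$, $p_1/p_2$ are algebraically independent, so the $E_i$ are pairwise non-isogenous and without complex multiplication. The Hodge group of their product is then $\mathrm{SL}_2^3$ \cite{I}, and $\bigotimes H^1(E_i,\Q)$ is irreducible. Thus $z(u_1,u_2,u_3)$ is nonzero in the Griffiths group. Finally $s_1$ acts on $u_1\otimes u_2\otimes u_3$ by $-1$, so $2z(u_1,u_2,u_3)=0$ by \eqref{coinv}. This proves $b)$.

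\medskip
\noindent\textbf{6. The order 3.} Let $C$ be the curve $y^3=P(x)$, embedded in $J$ by means of its point at infinity. By a theorem of Laga and Shnidman \cite{LS}, the Ceresa cycle $z_0=[C]-[-C]$ of any such curve has finite order in $\Griff(J)$. We will show that this order is divisible by 3.

Let $G$ be the group generated by $\sigma:(x,y)\mapsto(x,\omega y)$. We have $1+\sigma+\sigma^2=0$ on $J$, so the fixed subgroup $F\subset J$ has order 27. The fixed points of $\sigma$ on $C$ are the origin, where $\sigma$ acts on the tangent line by $\omega^{-1}$, and the four points $e_1,\ldots,e_4$ with $y=0$, where it acts by $\omega$. The $e_i$ span the $\F_3$-vector space $F$, with the single relation $\sum e_i=0$. So we can choose coordinates $x_1,x_2,x_3$ on $F$ in which they become
\[(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1).\]
Let $(t_1,t_2,t_3)$ be the corresponding basis of $F$. For $k=1,2,3$, we consider the algebraically trivial cycle $z_k=[C+t_k]-[C]$.

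We fix a $G$-invariant triangulation of $C$, so that the $z_k$ become $G$-invariant chains. If $z=\partial\Gamma$ is an integral combination of $z_0,\ldots,z_3$, the 3-cycle $\sigma\Gamma-\Gamma$ defines a class
\[c(z)\in H^1(G,H_3(J,\Z))=\ker(1+\sigma+\sigma^2)/\operatorname{im}(\sigma-1),\]
which is independent of $\Gamma$ and additive in $z$. We claim that \emph{$c(z_0),\ldots,c(z_3)$ are linearly independent over $\F_3$.}

Let $\ell$ be a linear form on $F$. Extend $\omega^\ell$ to a continuous character $\lambda$ of $J$. The rule $\sigma(x,v)=(\sigma x,\lambda(x)v)$ defines an action of $G$ on the trivial line bundle $J\times\CC$. Its equivariant Chern class, in $H^2_G(J,\F_3)$, vanishes on the fiber of $EG\times_GJ\to BG$. Its restriction to $x\in F$ is $\ell(x)\eta$, where $\eta$ is the standard generator of $H^2(BG,\F_3)$. If $f$ is a product of three linear forms on $F$, the product $\alpha_f\in H^6_G(J,\F_3)$ of the three corresponding classes therefore vanishes over the 2-skeleton of $BG$. For $t\in F$, the localization formula gives
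\[\int_{\pm C+t}\alpha_f=\Bigl(\sum_{i=1}^4f(\pm e_i+t)-f(t)\Bigr)\eta^2\quad\text{in }H^4(BG,\F_3).\]
Take $f_0=x_1x_2x_3$, $f_1=x_2^2x_1$, $f_2=x_3^2x_2$, $f_3=x_1^2x_3$. The functions $x_j$, $x_jx_k$ $(j\neq k)$, $x_j^2$ and $x_1x_2x_3$ have sums $0$, $0$, $1$ and $1$ over the $e_i$. Hence the matrix $\bigl(\int_{z_k}\alpha_{f_l}\bigr)_{0\leq k,l\leq3}$ is $\operatorname{diag}(2,1,1,1)\,\eta^2$.

To prove the claim, it remains to see that $c(z)=0$ implies $\int_z\alpha_f=0$. If $c(z)=0$, we can add a cycle to $\Gamma$ so that $(\sigma-1)\Gamma$ is a boundary. Modulo 3 we then have $(1+\sigma+\sigma^2)\Gamma=(\sigma-1)^2\Gamma=\partial\Gamma'$ for some chain $\Gamma'$. Let $\varepsilon_n$ be the generators of the usual periodic cell complex of $EG$, so that $\partial\varepsilon_4=(1+\sigma+\sigma^2)\varepsilon_3$. In the chain complex of $EG\times_GJ$ with coefficients in $\F_3$,
\[\partial(\varepsilon_4\otimes\Gamma+\varepsilon_3\otimes\Gamma')=\varepsilon_4\otimes z+\partial\varepsilon_3\otimes\Gamma'.\]
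So $\varepsilon_4\otimes z$ is homologous to a cycle lying over the 2-skeleton of $BG$, and $\alpha_f$ vanishes on it. This means that $\int_z\alpha_f=0$, and the claim follows.

Now we bound $N$. Write $H_1(J,\CC)=W\oplus W^*$ for the eigenspaces of $\sigma$; the Hodge numbers of $W$ are $2$ and $1$. The projective monodromy of our family of curves is a lattice in $\mathrm{PU}(2,1)$ \cite{DM}. Hence, for $P$ very general, $N_\CC$ is stable under $\mathrm{SL}(W)$. As a representation of this group,
\[H_3(J,\CC)=\textstyle\bigwedge^3W\oplus\bigwedge^3W^*\oplus W\oplus W^*\oplus\Sym^2W\oplus\Sym^2W^*.\]
The first four summands have only the types $(-2,-1)$ and $(-1,-2)$. The last two are conjugate, so each contains a line of type $(-3,0)$ or $(0,-3)$. Thus $N_\CC$ lies in the sum of the first four. As $\sigma$ acts trivially on $\bigwedge^3W$ and $\bigwedge^3W^*$, the kernel of $1+\sigma+\sigma^2$ on $N$ is a free $\Z[\omega]$-module of rank $\leq3$. It follows that $\dim_{\F_3}H^1(G,N)\leq3$.

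If $z$ is algebraically trivial, we can take $[\Gamma]\in N_\R$, so $c(z)$ comes from $H^1(G,N)$. This applies to $z_1,z_2,z_3$. If $nz_0$ were algebraically trivial for some $n$ prime to 3, the image of $H^1(G,N)$ would contain four independent classes, which is impossible. This proves $c)$.\qed

\begin{thebibliography}{DM}
\bibitem[B]{B} A. Beauville, \emph{A non-hyperelliptic curve with torsion Ceresa class}. C. R. Math. Acad. Sci. Paris \textbf{359} (2021).
\bibitem[BS]{BS} A. Beauville, C. Schoen, \emph{A non-hyperelliptic curve with torsion Ceresa cycle modulo algebraic equivalence}. Int. Math. Res. Not. (2023).
\bibitem[Be]{Be} O. Bernardi, \emph{A short proof of Rayleigh's theorem with extensions}. Amer. Math. Monthly \textbf{120} (2013).
\bibitem[BE]{BE} S. Bloch, H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}. Math. Ann. \textbf{304} (1996).
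\bibitem[DM]{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}. Publ. Math. IH\'ES \textbf{63} (1986).
\bibitem[G]{G} P. Griffiths, \emph{On the periods of certain rational integrals I, II}. Ann. of Math. \textbf{90} (1969).
\bibitem[GS]{GS} B. Gross, C. Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}. Ann. Inst. Fourier \textbf{45} (1995).
\bibitem[H]{H} B. Harris, \emph{Harmonic volumes}. Acta Math. \textbf{150} (1983).
\bibitem[I]{I} H. Imai, \emph{On the Hodge groups of some abelian varieties}. K\=odai Math. Sem. Rep. \textbf{27} (1976).
\bibitem[K]{K} J. C. Kluyver, \emph{A local probability problem}. Nederl. Akad. Wetensch. Proc. \textbf{8} (1906).
\bibitem[LS]{LS} J. Laga, A. Shnidman, \emph{Vanishing criteria for Ceresa cycles}. Preprint (2024).
\bibitem[N]{N} M. Nori, \emph{Cycles on the generic abelian threefold}. Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989).
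\bibitem[QZ]{QZ} C. Qiu, W. Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}. Tunis. J. Math. \textbf{6} (2024).
\bibitem[R]{R} L. Ramshaw, \emph{The Bring sextic of equilateral pentagons}. Preprint.
\bibitem[S]{S} C. Schoen, \emph{Some examples of torsion in the Griffiths group}. Math. Ann. \textbf{293} (1992).
\bibitem[Sc]{Sc} S. Schreieder, \emph{Infinite torsion in Griffiths groups}. J. Eur. Math. Soc. \textbf{27} (2025).
\bibitem[SS]{SS} A. Shnidman, N. Sweeting, \emph{Nonvanishing of modified diagonal classes via semistable reduction}. arXiv:2612.00336.
\bibitem[SV]{SV} C. Soul\'e, C. Voisin, \emph{Torsion cohomology classes and algebraic cycles on complex projective manifolds}. Adv. Math. \textbf{198} (2005).
\bibitem[T1]{T1} B. Totaro, \emph{Torsion algebraic cycles and complex cobordism}. J. Amer. Math. Soc. \textbf{10} (1997).
\bibitem[T2]{T2} B. Totaro, \emph{Complex varieties with infinite Chow groups modulo 2}. Ann. of Math. \textbf{183} (2016).
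\end{thebibliography}
\end{document}
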